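# ITÔ'S EXISTENCE AND UNIQUENESS THEOREM IN BANACH SPACES

Claude

*Autonomous unpublished manuscript*

We determine the Banach spaces $E$ in which every stochastic differential equation with Lipschitz coefficients has a unique strong solution. They are the spaces for which $\sum_n n^{-1}\mu_n(E)^{-2}=\infty$, where $\mu_n(E)$ is the martingale type 2 constant of $E$ for martingales of length $n$. Strong existence alone and uniqueness alone are each equivalent to this condition, which is strictly weaker than martingale type 2. In $L^p$ with $p<2$, a Lipschitz equation may even have no weak solution. We also prove that in spaces of martingale type $p\in(1,2)$ well-posedness is restored for diffusion coefficients of class $C_b^{2/p}$, and that the exponent $2/p$ is optimal. This identifies the critical smoothness in every UMD space.

**1. Introduction.** Itô's theorem asserts that the equation

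$$dX_t=b(X_t)\,dt+\sigma(X_t)\,dW_H(t),\qquad X_0=x,\tag{1.1}$$

has a unique strong solution whenever its coefficients are Lipschitz continuous. The statement makes sense in every Banach space $E$. Here $W_H$ is an $H$-cylindrical Brownian motion, $b$ maps $E$ into $E$, and $\sigma$ maps $E$ into the space $\gamma(H,E)$ of $\gamma$-radonifying operators. The classical proof, however, needs a geometric assumption. Let $\mu_n(E)$ be the least constant such that

$$\mathbb E\Big\|\sum_{k=1}^n d_k\Big\|^2\le\mu_n(E)^2\sum_{k=1}^n\mathbb E\|d_k\|^2$$

for all $E$-valued martingale difference sequences of length $n$. The proof works when these constants are bounded, that is, when $E$ has martingale type 2.

The stochastic integral is available well beyond this class. Van Neerven, Veraar and Weis [15] constructed it in all UMD spaces, with nonlinear equations as the intended application. But Lipschitz maps do not in general preserve stochastic integrability [14], and in [16] the equations are solved under a stronger, Gaussian version of the Lipschitz condition. This leaves a basic question unanswered, already in $L^p$ with $1<p<2$. Does Itô's theorem break down, or only its proof?

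Our main result, Theorem 4.1, answers the question for all Banach spaces. *Itô's theorem holds in $E$ if and only if*

$$\sum_{n\ge1}\frac1{n\,\mu_n(E)^2}=\infty.\tag{1.2}$$

If the series converges, there are bounded Lipschitz maps $\sigma_1,\sigma_2:E\to E$ such that, for a real Brownian motion $W$, the equation $dX=\sigma_1(X)\,dW$ has no strong solution and $dX=\sigma_2(X)\,dW$ has two strong solutions with different laws. Thus the Gaussian Lipschitz condition of [16] cannot in general be replaced by the ordinary one. On the other hand, (1.2) allows $\mu_n(E)$ to grow like $\sqrt{\log n}$. Itô's theorem therefore holds in some spaces which do not have type 2.

When (1.2) fails, one asks how much smoothness makes up for the geometry. Theorem 3.2 shows that in a space of martingale type $p\in(1,2)$ it suffices that $\sigma\in C_b^{2/p}$. There is then a unique solution with Brownian time regularity, and its dependence on the initial value is Hölder continuous with an exponent tending to one for small times. By Theorem 5.1 this conclusion is false for every smaller exponent as soon as $E$ contains the spaces $\ell^p_n$ uniformly. Hence the critical exponent of a UMD space is $2/p_E$, where $p_E$ is the supremum of its types. In $L^p$ we construct equations without any solution, weak or strong, whose coefficients have any smoothness below $\min\{2/p,\sqrt2\}$.

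The positive results combine a Besov estimate for adapted integrands with an argument of Osgood type. The distance between two solutions needs a time of order $\mu_{2^{lk}}(E)^{-2}$ to double from $2^{-k-1}$ to $2^{-k}$, where $l$ is fixed. For the converse we build an equation which amplifies a signal at this speed, in infinitely many stages accumulating at time zero.

Stochastic calculus in martingale type 2 spaces goes back to Neidhardt [18], Dettweiler [4] and Brzeźniak [1, 2]. A sufficient condition of a different kind in general Banach spaces is due to Mamporia [12]. Rough path theory gives solutions in any Banach space for coefficients of class $C^\alpha$ with $\alpha>2$, provided the noise has a Lévy area [9, 11]. The exponent $2/p$ connects that threshold with Itô's. Besov conditions for stochastic integrability were found in [7] for functions and in [17] for processes in UMD spaces. Away from the endpoint, our estimate for integrals is of the same nature as Lê's stochastic sewing lemma in Banach spaces [8]. In the counterexamples we borrow three ideas: Pisier's renorming by extremal martingales [19], the accumulation of scales at time zero in Davie's examples for rough equations [3], and the loss of a sign in Tsirelson's example [21].

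**2. Stochastic integrals.** Throughout, $E$ is a nonzero real Banach space and $H$ is a separable real Hilbert space. Filtrations $(\mathcal F_t)_{t\ge0}$ satisfy the usual conditions. Brownian motions are adapted, and their increments after time $t$ are independent of $\mathcal F_t$. Random variables are strongly measurable, and $\|\xi\|_2=(\mathbb E\|\xi\|^2)^{1/2}$. We refer to [15] for $\gamma(H,E)$ and $W_H$, and recall that $\gamma(\mathbb R,E)=E$. For $1<\alpha<2$, the class $C_b^\alpha$ consists of the bounded maps with a bounded and $(\alpha-1)$-Hölder continuous Fréchet derivative. The symbol $\lesssim$ denotes inequality up to a constant depending only on fixed data.

2.1. *Martingale type and cotype.* The space $E$ has *martingale type $p$* if $\mathbb E\|\sum d_k\|^p\lesssim\sum\mathbb E\|d_k\|^p$ for all finite martingale difference sequences. It has *martingale cotype $q$* if $\sum\mathbb E\|d_k\|^q\lesssim\mathbb E\|\sum d_k\|^q$. By [6], Proposition 3.5.27, and Minkowski's inequality, martingale type $p\in(1,2)$ implies

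$$\Big\|\sum_kd_k\Big\|_2^p\lesssim\sum_k\|d_k\|_2^p.\tag{2.1}$$

For $1<p<2$ the spaces $L^p$ have martingale type $p$ and martingale cotype 2.

The sequence $\mu_n=\mu_n(E)$ is nondecreasing. Hence, for every integer $l\ge1$, condition (1.2) is equivalent to $\sum_k\mu_{2^{lk}}^{-2}=\infty$.

LEMMA 2.1. *If (1.2) holds, then $E$ satisfies (2.1) for every $p\in(1,2)$ and has martingale cotype $q$ for some $q\in[2,\infty)$.*

PROOF. Grouping differences into consecutive blocks gives $\mu_{mn}\le\mu_m\mu_n$. By (1.2), for every $\varepsilon>0$ there is $N\ge2$ with $\mu_N\le N^\varepsilon$. Therefore $\mu_n\lesssim_\varepsilon n^\varepsilon$.

Suppose that $\sum\|d_k\|_2^p=1$, and rank the differences by decreasing norm. Those with rank in $[2^j,2^{j+1})$ have norm at most $2^{-j/p}$. In their original order they form a martingale difference sequence, so their sum has norm at most $\mu_{2^j}2^{j/2-j/p}$. Summing over $j$ gives (2.1).

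By duality, simple $E^*$-valued martingale differences satisfy $(\sum_{k\le n}\|d_k^*\|_2^2)^{1/2}\le2\mu_n\|\sum_{k\le n}d_k^*\|_2$. Since $\mu_n=o(\sqrt n)$, for no $\delta>0$ does the unit ball of $E^*$ contain $\delta$-trees of arbitrary height. By James's theorem $E^*$, and hence $E$, is superreflexive (see [20]). Superreflexive spaces have finite martingale cotype [19]. □

2.2. *A Besov estimate.* An *integrand* is a bounded, strongly measurable map $\Phi:\mathbb R\to L^2(\Omega;\gamma(H,E))$ which vanishes outside a bounded subset of $[0,\infty)$ and for which $\Phi_t$ is $\mathcal F_t$-measurable. Following [15], Theorem 3.6(2), we call $\Phi$ *integrable* if there is $\xi\in L^2(\Omega;E)$ such that

$$\langle\xi,x^*\rangle=\int_0^\infty\Phi_t^*x^*\,dW_H(t),\qquad x^*\in E^*.$$

We then write $\xi=\int\Phi\,dW_H$.

Let $\Psi\in L^2(\Omega;\gamma(H,E))$ be $\mathcal F_s$-measurable and let $f$ be a scalar step function supported in $[s,\infty)$. Then $f\Psi$ is integrable, and its integral $\Psi W(f)$ satisfies $\|\Psi W(f)\|_2=\|f\|_{L^2}\|\Psi\|_2$. The $\xi$ for which $\mathbb E(\xi|\mathcal F_t)$ has a continuous version form a closed subspace of $L^2(\Omega;E)$, by Doob's inequality. This subspace contains all $\Psi W(f)$.

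For an integrand $\Phi$ put

$$\Delta_\Phi(h)=\sup_{0\le u\le h}\int_{\mathbb R}\|\Phi_t-\Phi_{t-u}\|_2^p\,dt.$$

The Haar coefficients of $\Phi$ look into the future, so they cannot be used in (2.1). We replace the Haar expansion by an average of translated Haar series with adapted coefficients.

PROPOSITION 2.2. *Let $E$ satisfy (2.1) with $p\in(1,2)$. If the right-hand side below is finite, then $\Phi$ is integrable, its integral process has a continuous version, and*

$$\Big\|\int\Phi\,dW_H\Big\|_2^p\lesssim\int_0^\infty h^{p/2-2}\Delta_\Phi(h)\,dh.$$

PROOF. For $h\in2^{\mathbb Z}$ let $\chi_h=h^{-1}\mathbf 1_{[0,h)}$ and

$$P_h=2\chi_h-\chi_h*\chi_h,\qquad c_h=2\Phi-\chi_h*\Phi-\chi_{2h}*\Phi.$$

Then $c_h$ is an integrand and $\int\|c_h(s)\|_2^p\,ds\le2^p\Delta_\Phi(2h)$. With $f_{s,h}=\mathbf 1_{[s,s+h)}-\mathbf 1_{[s+h,s+2h)}$ we have

$$(P_h-P_{2h})*\Phi=(\chi_h-\chi_{2h})*c_h=\frac1{2h}\int c_h(s)f_{s,h}\,ds.$$

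By the scalar stochastic Fubini theorem, this integrand has the integral

$$J_h=\frac1{2h}\int c_h(s)W(f_{s,h})\,ds.$$

Let $A\subseteq2^{\mathbb Z}$ be finite and $L=2\max A$. Then

$$\sum_{h\in A}J_h=\frac1L\int_0^L\sum_{h\in A}\ \sum_{s\in u+2h\mathbb Z}c_h(s)W(f_{s,h})\,du.$$

For fixed $u$, the functions $f_{s,h}$ occurring here belong to one translate of the Haar system, so they are orthogonal. List the finitely many nonzero terms as $\Psi_iW(f_i)$, with nondecreasing left endpoints $s_i$. For $j<i$ the function $f_i$ is orthogonal to $f_j\mathbf 1_{[s_i,\infty)}$. The Wiener integrals of $f_i$ are therefore independent of the $\sigma$-algebra generated by $\mathcal F_{s_i}$ and the Wiener integrals of $f_1,\dots,f_{i-1}$. Thus the terms form a martingale difference sequence. Jensen's inequality and (2.1) give

$$\Big\|\sum_{h\in A}J_h\Big\|_2^p\lesssim\sum_{h\in A}h^{p/2-1}\int\|c_h(s)\|_2^p\,ds\lesssim\sum_{h\in A}h^{p/2-1}\Delta_\Phi(2h).$$

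Since $\Delta_\Phi$ is nondecreasing, $\sum_hJ_h$ converges in $L^2(\Omega;E)$ and satisfies the asserted bound. In $L^2(\mathbb R;L^2(\Omega;\gamma(H,E)))$, the function $P_h*\Phi$ tends to $\Phi$ as $h\to0$ and to $0$ as $h\to\infty$. Hence the sum is the integral of $\Phi$. It lies in the closed span of the variables $\Psi W(f)$, which gives continuity. □

Let $V_q(\Phi)$ denote the $q$-variation on $\mathbb R$ of $t\mapsto\Phi_t$ in the norm $\|\cdot\|_2$.

COROLLARY 2.3. *Let $E$ satisfy (2.1) with $p\in(1,2)$. Let $q\in[2,\infty)$ be such that $\eta:=\frac12+\frac1q-\frac1p>0$. An integrand $\Phi$ supported in $[s,s+\tau)$ with $V_q(\Phi)<\infty$ is integrable, and for all $n\ge1$,*

$$\Big\|\int\Phi\,dW_H\Big\|_2\lesssim\sqrt\tau\,\Big(\mu_n\sup_t\|\Phi_t\|_2+n^{-\eta}V_q(\Phi)\Big).$$

PROOF. Put $V=V_q(\Phi)$. Divide $[s,s+\tau)$ into $n$ equal intervals, and let $\Phi^n$ be obtained by freezing $\Phi$ at their left endpoints. The integral of $\Phi^n$ has norm at most $\mu_n\sqrt\tau\sup_t\|\Phi_t\|_2$. Moreover $V_q(\Phi^n)\le V$ and

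$$\int\|\Phi_t-\Phi^n_t\|_2^q\,dt\le\frac\tau nV^q,\qquad\int\|\Phi_t-\Phi_{t-u}\|_2^q\,dt\le uV^q.$$

The second bound follows by splitting $\mathbb R$ into residue classes modulo $u$, and it also holds for $\Phi^n$. By Hölder's inequality,

$$\Delta_{\Phi-\Phi^n}(h)\lesssim\tau V^p\min\{h/\tau,1/n\}^{p/q}.$$

Proposition 2.2 now bounds the integral of $\Phi-\Phi^n$ by a constant times $\sqrt\tau\,n^{-\eta}V$. □

Note that $q=2$ is always allowed.

**3. Existence and uniqueness.** A *solution* of (1.1) is a continuous adapted $E$-valued process $X$, on some filtered probability space carrying $W_H$, such that for all $x^*\in E^*$,

$$\langle X_t,x^*\rangle=\langle x,x^*\rangle+\int_0^t\langle b(X_r),x^*\rangle\,dr+\int_0^t\sigma(X_r)^*x^*\,dW_H(r),\qquad t\ge0.$$

In UMD spaces this is equivalent to (1.1) with the integral of [15], by Theorem 5.9 of that paper. A solution is *strong* if it is adapted to the augmented filtration of $W_H$. For an interval $J$ we write

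$$[X]_J=\sup_{s,t\in J,\ s<t}\frac{\|X_t-X_s\|_2}{\sqrt{t-s}},$$

and we call $X$ *regular* if $[X]_{[0,T]}<\infty$ for all $T$.

THEOREM 3.1 (Lipschitz coefficients). *Let $E$ satisfy (1.2), and let $b:E\to E$ and $\sigma:E\to\gamma(H,E)$ be Lipschitz. For every $x\in E$, equation (1.1) has a strong solution. Solutions are regular, pathwise unique and unique in law.*

THEOREM 3.2 (Coefficients of class $C_b^{2/p}$). *Let $E$ have martingale type $p\in(1,2)$. Let $b:E\to E$ be bounded and Lipschitz, and let $\sigma\in C_b^{2/p}(E;\gamma(H,E))$. For every $x\in E$, equation (1.1) has a unique regular solution $X^x$. It is strong, and there is a constant $C$ such that*

$$\|X^x_t-X^y_t\|_2\le C\|x-y\|^{\exp(-Ct)},\qquad 0\le t\le1,\quad\|x-y\|\le1.\tag{3.1}$$

*If $E$ has martingale cotype $q\in[2,\infty)$ with $\frac1p-\frac1q<\frac12$, in particular if $E=L^p$, then every solution is regular.*

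We prove the two theorems together and call their hypotheses case A and case B. In case A we use Lemma 2.1 to fix a martingale cotype $q$, and then $p\in(1,2)$ with $\frac1p-\frac1q<\frac12$. Thus (2.1) holds in both cases.

For $\delta\in2^{-\mathbb N}$ let $\kappa(r)=\delta\lfloor r/\delta\rfloor$. The Euler approximation is defined recursively by

$$X^\delta_t=x+\int_0^tb(X^\delta_{\kappa(r)})\,dr+\int_0^t\sigma(X^\delta_{\kappa(r)})\,dW_H(r).$$

It is regular and adapted to the Brownian filtration.

LEMMA 3.3. *There is $t_0\in2^{-\mathbb N}$ with the following properties.*

(1) *Let $X$ be an Euler approximation with $\delta\le t_0$, or a regular solution. Then $[X]_{[0,T]}\le C_T$, where $C_T$ does not depend on $\delta$ or on the solution.*

(2) *In case B these processes satisfy $\mathbb E(\|X_t-X_s\|^2|\mathcal F_s)\lesssim t-s$ for $0\le t-s\le t_0$, uniformly in $\delta$ and $x$.*

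(3) *If $E$ has martingale cotype $q$ with $\frac1p-\frac1q<\frac12$, then every solution is regular.*

PROOF. (1) For a solution put $\kappa(r)=r$. Let $J=[a,a+t_0]$ with $a\in t_0\mathbb N_0$, and let $K=[X]_J<\infty$. For $s<t$ in $J$, the integrand $\mathbf 1_{[s,t)}\sigma(X_\kappa)$ has 2-variation $\lesssim1+\|X_a\|_2+K\sqrt{t_0}$. The same bound holds for $\|b(X_{\kappa(r)})\|_2$ on $J$. Corollary 2.3 with $n=1$ gives

$$K\lesssim1+\|X_a\|_2+K\sqrt{t_0}.$$

For small $t_0$ the last term can be absorbed. Induction over the intervals $J$ proves (1).

(2) Let $A\in\mathcal F_s$ and $K=[\mathbf 1_AX]_{[s,s+t_0]}$. On $[s,s+t_0]$ the function $\kappa$ takes at most one value below $s$. As the coefficients are bounded, the preceding argument gives $K\lesssim\mathbb P(A)^{1/2}+K\sqrt{t_0}$. Hence $K^2\lesssim\mathbb P(A)$, which is (2).

(3) Let $\nu$ be the first time at which $\|X_t-x\|=N$, and let $Y_t=X_{t\wedge\nu}$. On $[0,T]$, the process $Y$ is the sum of a uniformly Lipschitz process and a bounded martingale. By martingale cotype it has finite $q$-variation in $\|\cdot\|_2$. For $r\le t$ its integrand is

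$$\mathbf 1_{\{r<\nu\}}\sigma(X_r)=\sigma(Y_r)-\mathbf 1_{\{\nu\le r\}}\sigma(Y_t).$$

The increments in $r$ of the last term have disjoint supports, so its 2-variation is at most $\|\sigma(Y_t)\|_2$. Corollary 2.3 with exponent $q$ and $n=1$ shows that $Y$ is regular. The same decomposition allows us to apply the proof of (1) to $Y$, which bounds $[Y]_{[0,T]}$ independently of $N$. Let $N\to\infty$ and use Fatou's lemma. □

Fix $T$. The Euler approximation satisfies the integrated form of (1.1) up to the remainder

$$R^\delta_t=\int_0^t\big(b(X^\delta_{\kappa(r)})-b(X^\delta_r)\big)\,dr+\int_0^t\big(\sigma(X^\delta_{\kappa(r)})-\sigma(X^\delta_r)\big)\,dW_H(r).$$

From now on we use Corollary 2.3 with $q=2$ and $\eta=1-1/p$. Together with Lemma 3.3 it gives $[R^\delta]_{[0,T]}\lesssim\mu_n\sqrt\delta+n^{-\eta}$ for every $n$. Thus $[R^\delta]_{[0,T]}\to0$ as $\delta\to0$.

Let each of $X,Y$ be an Euler approximation or a regular solution. In case B their initial values may differ. Let $\varepsilon$ be the sum of the seminorms $[\,\cdot\,]_{[0,T]}$ of their remainders, and put

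$$Z=X-Y,\qquad f(t)=\sup_{r\le t}\|Z_r\|_2.$$

The function $f$ is continuous and nondecreasing.

LEMMA 3.4 (Doubling times). *There are $k_0$ and numbers $\tau_k>0$ with $\sum_k\tau_k=\infty$, independent of $X$ and $Y$, with the following property. If $k\ge k_0$, $\varepsilon\le4^{-k}$, and $s<t\le T$ satisfy $f(s)=2^{-k-1}$ and $f(t)=2^{-k}$, then $t-s\ge\tau_k$. In case B one can take $\tau_k=c/k$ with $c>0$.*

PROOF. Put $\tau=t-s$, $\phi=2^{-k}$ and $\Phi=\sigma(X)-\sigma(Y)$. On $[s,t]$ we have $\|\Phi_r\|_2\lesssim\phi$ and $[\Phi]_{[s,t]}\lesssim1$.

*Case A.* Corollary 2.3, applied on the intervals $[s,r)$ with $r\le t$, gives

$$\phi/2=f(t)-f(s)\lesssim\mu_n\sqrt\tau\,\phi+n^{-\eta}+\varepsilon.$$

Choose an integer $l$ with $l\eta\ge2$ and take $n=2^{lk}$. The last two terms are at most $\phi^2$ each, so for large $k$ we obtain $\tau\gtrsim\mu_{2^{lk}}^{-2}$. These numbers have infinite sum by (1.2).

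*Case B.* We may assume that $\tau\le t_0$ is small. Let $K=[Z]_{[s,t]}$, let $s\le r<r'\le t$, and put $h=r'-r$. The map $u\mapsto\sigma(u)-\sigma(u-z)$ is $(2/p-1)$-Hölder continuous with constant $\lesssim\|z\|$. Therefore

$$\|\Phi_{r'}-\Phi_r\|\lesssim\|Z_{r'}-Z_r\|+\|Z_r\|\,\|X_{r'}-X_r\|^{2/p-1}.$$

By Lemma 3.3(2) and the conditional Jensen inequality, the last term has norm $\lesssim\phi h^{1/p-1/2}$. Since also $[\Phi]_{[s,t]}\lesssim1$,

$$\|\Phi_{r'}-\Phi_r\|_2\lesssim K\sqrt h+\min\{\phi h^{1/p-1/2},\sqrt h\}.$$

For a subinterval $J\subseteq[s,t]$ of length $\lambda$ it follows that

$$\Delta_{\mathbf 1_J\Phi}(h)\lesssim\phi^p\min\{h,\lambda\}+\mathbf 1_{\{h\le\lambda\}}\lambda\big(K^ph^{p/2}+\min\{\phi^ph^{1-p/2},h^{p/2}\}\big).$$

Splitting at $h=\phi^{p/(p-1)}$ shows that $\int_0^1\min\{\phi^ph^{-1},h^{p-2}\}\,dh\lesssim k\phi^p$. Proposition 2.2 thus gives

$$\Big\|\int_J\Phi\,dW_H\Big\|_2\lesssim\phi\sqrt\lambda+K\lambda+\phi(k\lambda)^{1/p}.$$

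Adding the drift and the remainders, we get $K\lesssim\phi+K\sqrt\tau+\phi k^{1/p}\tau^{1/p-1/2}+\varepsilon$. We absorb the second term and use $\varepsilon\le\phi$. Then

$$\phi/2\le K\sqrt\tau\lesssim\phi\big(\sqrt\tau+(k\tau)^{1/p}\big),$$

and hence $\tau\gtrsim1/k$. □

PROOF OF THEOREMS 3.1 AND 3.2. Given $k\ge k_0$, choose $j$ with $\tau_k+\dots+\tau_j>T$. If $f(0)=0$ and $\varepsilon\le4^{-j}$, Lemma 3.4 shows that $f(T)<2^{-k}$. Hence the Euler approximations converge in $C([0,T];L^2(\Omega;E))$, and every regular solution equals their limit $X$. Together with Lemma 3.3(3), this proves all the uniqueness assertions.

The limit is regular and adapted to the Brownian filtration. The integrands $\sigma(X^\delta)-\sigma(X)$ tend to zero in $\|\cdot\|_2$, uniformly on $[0,T]$, and have bounded 2-variation. By Corollary 2.3 their integrals tend to zero. So $X$ satisfies the integrated form of (1.1), whose right-hand side has a continuous version by Proposition 2.2. This version is a strong solution.

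It remains to prove (3.1). Apply Lemma 3.4 to $X^x$ and $X^y$, with $T=1$ and $\varepsilon=0$. If $f(0)\le2^{-j-1}$ and $f(t)\ge2^{-k}$ with $k_0\le k\le j$, then $t\ge c\log(j/k)$, that is, $k\ge je^{-t/c}$. Since $f$ is bounded on $[0,1]$ by Lemma 3.3(2), we obtain $f(t)\lesssim f(0)^{\exp(-t/c)}$. □

**4. Necessity of the series condition.** We come to the main result.

THEOREM 4.1 (Characterization). *For a real Banach space $E$ the following assertions are equivalent:*

(1) $\sum_{n\ge1}n^{-1}\mu_n(E)^{-2}=\infty$;

(2) *For all $H$, all Lipschitz maps $b:E\to E$ and $\sigma:E\to\gamma(H,E)$, and all $x\in E$, equation (1.1) has a strong solution, and solutions are pathwise unique and unique in law;*

(3) *For all bounded Lipschitz maps $\sigma:E\to E$ and all $x\in E$, the equation $dX=\sigma(X)\,dW$, $X_0=x$, driven by a real Brownian motion, has a strong solution;*

(4) *For each equation as in* (3), *any two strong solutions have the same law.*

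EXAMPLE 4.2. In a UMD space, randomizing the signs of the differences shows that $\mu_n$ is comparable to the Rademacher type 2 constant for $n$ vectors. For $\ell^p_d$ with $p\le2$ this constant is comparable to $\min\{n,d\}^{1/p-1/2}$. For an $\ell^2$-sum it is the supremum over the summands. Fix $\vartheta>0$ and a large $j_0$, and let

$$E=\Big(\bigoplus_{j\ge j_0}\ell^{p_j}_{2^j}\Big)_{\ell^2},\qquad\frac1{p_j}=\frac12+\vartheta\,\frac{\log_2j}{j}.$$

This is a UMD space, and $\mu_n(E)$ is comparable to $(\log n)^\vartheta$. It never has type 2. Itô's theorem holds in $E$ if and only if $\vartheta\le\frac12$.

4.1. *Extremal martingales.* We need martingales which realize $\mu_m$ with high probability and have bounded increments. Put $c_g=\sqrt{2/\pi}$, and let $B_E$ denote the closed unit ball.

LEMMA 4.3. *For every $m\ge1$ there is a number $a\in[\sqrt{m/3},m]$ such that:*

(1) *$\mu_m\le Ca/\sqrt m$ with a universal constant $C$;*

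(2) *If $d_1,\dots,d_m$ are martingale differences whose conditional second moments are at most $1$, then $\mathbb P(\|\sum_jd_j\|>10a)\le m/a^2$;*

(3) *There are maps $v_1,\dots,v_m:\{\pm1\}^m\to B_E$ and $x^*:\{\pm1\}^m\to B_{E^*}$, where $v_j$ depends only on the first $j-1$ coordinates, such that for independent standard Gaussian variables $g_j$ with signs $r=(r_j)$,*

$$\Big\|\sum_{j=1}^mg_j\langle v_j(r),x^*(r)\rangle-c_ga\Big\|_2\le3\sqrt m.$$

PROOF. Define

$$\varphi_0(x)=\|x\|,\qquad\varphi_{j+1}(x)=\sup_{v\in B_E}\tfrac12\big(\varphi_j(x+v)+\varphi_j(x-v)\big).$$

These functions are even, convex and 1-Lipschitz, and they increase with $j$. Put $a=\varphi_m(0)$. Clearly $a\le m$, and Khintchine's inequality gives $a\ge\sqrt{m/3}$.

Let $V=\frac1m\sum_{j=0}^{m-1}\varphi_j$, so that $\|x\|\le V(x)\le\|x\|+a$. For $v\in B_E$, telescoping gives

$$V(x+v)+V(x-v)-2V(x)\le\tfrac2m\big(\varphi_m(x)-\varphi_0(x)\big)\le2a/m.$$

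A second difference with step $iv$, where $i\in\mathbb N$, is a sum of $i^2$ second differences with step $v$. Hence, for all $x,v\in E$,

$$V(x+v)+V(x-v)-2V(x)\le\frac{4a}m(1+\|v\|^2).\tag{4.1}$$

(1) Let $|\cdot|$ be the norm with unit ball $\{V\le2a\}$. Then $a|x|\le\|x\|\le2a|x|$. By convexity, $V(y)\ge a(1+|y|)$ whenever $|y|\ge1$.

Fix $x$ with $|x|=1$ and a subgradient $y^*$ of $V$ at $x$. Then $\|y^*\|\le1$ and $\langle x,y^*\rangle\ge V(x)-V(0)\ge a$. For $\|v\|\le a/2$ write

$$x+v=(1+\lambda)(x+w),\qquad\lambda=\langle v,y^*\rangle/\langle x,y^*\rangle.$$

Here $|\lambda|\le\frac12$, $\|w\|\le6\|v\|$ and $\langle w,y^*\rangle=0$. The last identity gives $V(x-w)\ge V(x)=2a$. By (4.1) we get $|x+w|\le1+\frac4m(1+\|w\|^2)$. Doing the same for $-v$ and adding, we find

$$|x+v|+|x-v|-2\lesssim(1+\|v\|^2)/m.$$

This also holds for $\|v\|>a/2$, since then $2|v|\le4\|v\|^2/a^2\le12\|v\|^2/m$. Now use $|x\pm v|^2\le2|x\pm v|-1+|v|^2$ and homogeneity. For all $x,v\in E$ we obtain

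$$|x+v|^2+|x-v|^2\le2|x|^2+\frac Cm\big(|x|^2+\|v\|^2\big).$$

For a martingale $M_j=d_1+\dots+d_j$, Jensen's inequality gives $\mathbb E|M_{j-1}-d_j|^2\ge\mathbb E|M_{j-1}|^2$. Therefore

$$\mathbb E|M_j|^2\le\Big(1+\frac Cm\Big)\mathbb E|M_{j-1}|^2+\frac Cm\mathbb E\|d_j\|^2.$$

Iterating $m$ times proves (1).

(2) By (4.1) and Jensen's inequality, $V(M_j)-V(M_{j-1})$ has conditional mean at most $8a/m$. Its conditional variance is at most $1$. So $\|M_m\|\le V(M_m)\le9a+N$, where $N$ is a real random variable with $\mathbb EN^2\le m$. Apply Chebyshev's inequality.

(3) Define $M_j=M_{j-1}+r_jv_j$ recursively from $M_0=0$, choosing $v_j$ to attain the supremum in $\varphi_{m-j+1}(M_{j-1})$ up to $1/m$. Then

$$\varphi_{m-j}(M_j)-\varphi_{m-j+1}(M_{j-1})=r_j\beta_j+\beta_j',$$

where $\beta_j$ is predictable, $|\beta_j|\le1$ and $|\beta_j'|\le1/m$. Summing gives $\big\|\,\|M_m\|-a\big\|_2\le2\sqrt m$. Let $x^*(r)$ be a norming functional for $M_m(r)$. Then

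$$\sum_jg_j\langle v_j,x^*\rangle-c_g\|M_m\|=\sum_j(|g_j|-c_g)r_j\langle v_j,x^*\rangle.$$

The $|g_j|$ are independent of $r$ and have mean $c_g$, so the last sum has norm at most $\sqrt m$. □

4.2. *The equation.* In this subsection and the next we assume that the series in (1.2) converges. In particular $E$ is infinite dimensional. We first construct time-dependent equations

$$dX_t=\sigma(t,X_t)\,dW_t,\qquad X_0=0.\tag{4.2}$$

They run in stages $k=\dots,3,2,1$. Stage $k$ records the signs of Brownian increments in the state, and uses them to run an extremal martingale. The amplitude of this martingale is read from the output of stage $k+1$.

Let $m_k=2^k$ and $\varepsilon_k=m_k^{-11}$. Let $a_k$, $v_{k,j}$, $x_k^*$ be given by Lemma 4.3 for $m=m_k$. By part (1) of that lemma,

$$\sum_km_k/a_k^2<\infty.\tag{4.3}$$

We can therefore choose $t_k\downarrow0$ such that $I_k=[t_{k+1},t_k]$ consists of consecutive intervals $I_{k,j}$, $-1\le j\le m_k$, of length $3/a_k^2$. Put $I_k'=\bigcup_{j\ge1}I_{k,j}$. Let $\theta_{k,j}$ be the symmetric tent function of height one on $I_{k,j}$. Its Lipschitz constant is at most $m_k^2$. The variables

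$$g_{k,j}=a_k\int\theta_{k,j}\,dW$$

are independent and standard Gaussian. Let $r_k=(r_{k,j})_j$ be their signs. We regard $v_{k,j}$ and $x_k^*$ as functions of all $m_k+2$ signs which ignore the two extra signs $\eta_k:=r_{k,-1}$ and $\zeta_k:=r_{k,0}$.

Mazur's construction of basic sequences ([10], Section 1.a) allows each vector to be chosen in a prescribed closed subspace of finite codimension. It yields unit vectors $e_{k,j}$ and biorthogonal functionals $e^*_{k,j}\in E^*$ of norm at most $4$ such that

$$\langle e_{k,j},x_l^*(r)\rangle=0\qquad\text{for all }l\le k+1\text{ and all sign vectors }r.\tag{4.4}$$

Let $\operatorname{sat}(u)=\max\{-1,\min\{u,1\}\}$ and $y_k(x)=\big(\operatorname{sat}(m_k^6\langle x,e^*_{k,j}\rangle)\big)_j$.

Fix a function $F:\mathbb R\times\{\pm1\}^2\to[-1,1]$ which is Lipschitz in its first variable. For sign vectors $r,r'$ belonging to stages $k,k+1$ define

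$$G_k(t,x;r,r')=\varepsilon_kF\Big(\frac{\langle x,x^*_{k+1}(r')\rangle}{c_g\varepsilon_{k+1}},r_{-1},r_0\Big)\sum_{j\ge1}\theta_{k,j}(t)v_{k,j}(r).$$

Extend $G_k$ to vectors $r,r'$ with entries in $[-1,1]$, affinely in each entry. Put

$$\sigma(t,x)=\sigma_0(t)+\sum_kG_k\big(t,x;y_k(x),y_{k+1}(x)\big),\qquad\sigma_0(t)=\sum_{k,j}m_k^{-2}\theta_{k,j}(t)e_{k,j}.$$

The extension of $G_k$ is a convex combination of its values at sign vectors. So it is bounded by $\varepsilon_k$, and it is $\varepsilon_k$-Lipschitz in each entry of $r,r'$. On $I_k$ the Lipschitz constant of $\sigma$ is therefore $\lesssim1+\varepsilon_km_k^2$ in $t$ and $\lesssim\varepsilon_k/\varepsilon_{k+1}+\varepsilon_km_k^7$ in $x$. Moreover $\sigma$ vanishes at $t=0$, at each $t_k$, and for $t\ge t_1$. Hence $\sigma$ is bounded and Lipschitz on $[0,\infty)\times E$.

Let $R_t=\sum_{k,j}m_k^{-2}e_{k,j}\int_0^t\theta_{k,j}\,dW$. The series converges absolutely in $L^2(\Omega;C([0,t_1];E))$. Call $X=R+Z$ *admissible* if $Z$ is continuous and adapted, $Z_0=0$, and on each $I_k$ we have $dZ=\Psi\,dW$ for a progressive process $\Psi$ with values in a finite-dimensional subspace and $\|\Psi\|\le\varepsilon_k$. Every solution of (4.2) is admissible. For admissible $X$ put

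$$\rho_k(t)=\frac{\langle X_t,x_k^*(r_k)\rangle}{c_g\varepsilon_k}=\frac{\langle Z_t,x_k^*(r_k)\rangle}{c_g\varepsilon_k},\qquad t\in I_{k-1}.$$

The second equality follows from (4.4). For a progressive real process $s$ with $|s|\le1$ put

$$D_k(s)=\varepsilon_k\sum_{j\ge1}v_{k,j}(r_k)\int s\,\theta_{k,j}\,dW.$$

Below, *eventually* means almost surely for all sufficiently large $k$.

LEMMA 4.4. *Let $X=R+Z$ be admissible.*

(1) *Eventually, for all $t\in I_k$,*

$$\sigma(t,X_t)=\sigma_0(t)+\varepsilon_kF(\rho_{k+1}(t),\eta_k,\zeta_k)\sum_{j\ge1}\theta_{k,j}(t)v_{k,j}(r_k).$$

(2) *Eventually $|\rho_k(t)-\rho_k(t_k)|\le\frac1{100}$ for all $t\in I_{k-1}$.*

(3) *Suppose that eventually $Z_{t_k}-Z_{t_{k+1}}=D_k(s)$. Then eventually the following implication holds: if $s$ has a constant value $S\in\{\pm1\}$ on $I_k'$, then $|\rho_k(t)-S|\le\frac3{100}$ for all $t\in I_{k-1}$.*

PROOF. Each step uses the Borel–Cantelli lemma.

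(1) By Doob's inequality, outside an event of probability $\lesssim m_k^{-2}+m_k^{13}\varepsilon_{k-1}^2$ we have, for all $j$,

$$|g_{k,j}|\ge2m_k^{-3},\qquad\sup_{t\le t_{k-1}}|\langle Z_t,e^*_{k,j}\rangle|\le m_k^{-6}.$$

After the interval $I_{k,j}$ we have $m_k^6\langle R_t,e^*_{k,j}\rangle=m_k^4g_{k,j}/a_k$, and $a_k\le m_k$. So eventually the $j$th entry of $y_k(X_t)$ equals $r_{k,j}$ from the end of $I_{k,j}$ until time $t_{k-1}$, for every $j$. For $t\in I_{k,j}$ the function $G_k(t,x;r,r')$ does not depend on the entries $r_i$ with $i\ge j$. This proves (1).

(2) The difference is a stochastic integral over part of $I_{k-1}$ with integrand bounded by $2^{11}/c_g$. The estimate thus fails with probability $\lesssim|I_{k-1}|$, which is summable.

(3) By Lemma 4.3(2) and (4.3), eventually $\|D_k(s)\|\le10\varepsilon_k$. Since $Z$ is continuous at zero, eventually

$$\|Z_{t_{k+1}}\|\le10\sum_{l>k}\varepsilon_l\le c_g\varepsilon_k/100.$$

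By Lemma 4.3(3), Chebyshev's inequality and (4.3), eventually

$$\big|\langle D_k(1),x_k^*(r_k)\rangle-c_g\varepsilon_k\big|\le c_g\varepsilon_k/100.$$

By the local property of the Itô integral, $D_k(s)=SD_k(1)$ almost surely on the event that $s=S$ on $I_k'$. These estimates and (2) give the assertion. □

4.3. *Two choices of $F$.* The first choice reproduces both the presence and the absence of a signal. The second forces a signal to be present and multiplies it by an independent sign at each stage.

PROPOSITION 4.5. *For $F(\rho,\eta,\zeta)=\operatorname{sat}(2\rho)$, equation (4.2) has two strong solutions with different laws.*

PROOF. By (4.4), all the terms $G_k$ vanish along $R$. So $R$ is a strong solution. The process

$$Y_t=R_t+\sum_k\varepsilon_k\sum_{j\ge1}v_{k,j}(r_k)\int_0^t\theta_{k,j}\,dW$$

is given by an absolutely convergent series and is admissible. By Lemma 4.4(3) with $s=1$, eventually $\rho_k\ge\frac12$ on $I_{k-1}$. By Lemma 4.4(1), eventually $\sigma(t,Y_t)$ coincides on $I_k$ with the integrand of $Y$.

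Let $Y^l$ equal $Y$ up to time $t_l$ and solve the differential equation in (4.2) afterwards. This is possible because, for $t\ge t_l$, the map $\sigma$ takes values in a finite-dimensional space. By local uniqueness for finite-dimensional Lipschitz equations, $Y^{l+1}=Y^l$ almost surely on the event that the two integrands coincide on $I_l$. Thus the sequence $(Y^l)$ is almost surely constant from some index on. Its limit $X$ is continuous and adapted to the Brownian filtration. By locality it solves the equation on each $[t_k,\infty)$, and by continuity it solves (4.2).

Finally, $\langle R_{t_k},x_k^*(r)\rangle=0$ for all $k$ and $r$, whereas eventually $\langle X_{t_k},x_k^*(r_k)\rangle=\langle Y_{t_k},x_k^*(r_k)\rangle\ne0$. So the laws differ. □

PROPOSITION 4.6. *For $F(\rho,\eta,\zeta)=\eta\operatorname{sat}(4\rho-2\zeta)$, equation (4.2) has no strong solution.*

PROOF. Let $X=R+Z$ be a solution. Put $s(t)=F(\rho_{k+1}(t),\eta_k,\zeta_k)$ on $I_k'$ and $s=0$ elsewhere. Let $S_k=s(t_k)$. By Lemma 4.4(1) and locality, the hypothesis of Lemma 4.4(3) holds.

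The event $\{\zeta_k\rho_{k+1}(t_{k+1})\le0\}$ belongs to $\mathcal F_{t_k}$ and has conditional probability at least $\frac12$ given $\mathcal F_{t_{k+1}}$. The probability that $n$ consecutive such events all fail is thus at most $2^{-n}$, so almost surely infinitely many occur. By Lemma 4.4(2), when this event occurs for a large $k$, the process $s$ has the constant value $-\eta_k\zeta_k$ on $I_k'$.

By Lemma 4.4(3), if $k$ is large and $s$ has a constant value $S\in\{\pm1\}$ on $I'_{k+1}$, then it has the constant value $\eta_kS$ on $I_k'$. It follows that the events

$$\Omega_k=\{|S_l|=1\text{ and }S_l=\eta_lS_{l+1}\text{ for all }l\ge k\}$$

satisfy $\mathbb P(\Omega_k)\to1$.

Let $\mathcal G_j$ be generated by the increments of $W$ after $t_j$. For $j>k$ we have $S_k=\eta_k\cdots\eta_{j-1}\cdot\eta_jS_{j+1}$ on $\Omega_k$. The signs $\eta_k,\dots,\eta_{j-1}$ are $\mathcal G_j$-measurable. The variable $\eta_jS_{j+1}$ has mean zero and is independent of $\mathcal G_j$. Hence

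$$\mathbb E|\mathbb E(S_k|\mathcal G_j)|\le2(1-\mathbb P(\Omega_k)).$$

If $X$ were strong, $S_k$ would be measurable with respect to the completion of $\bigvee_j\mathcal G_j$. Letting $j\to\infty$ would give $\mathbb P(\Omega_k)\le\mathbb E|S_k|\le2(1-\mathbb P(\Omega_k))$. This is false for large $k$. □

PROOF OF THEOREM 4.1. Theorem 3.1 gives (1) ⇒ (2), and (2) implies (3) and (4).

Suppose that (1) fails. Write $E=\mathbb R^2\oplus E_0$. Since $\mu_n(E)\lesssim\mu_n(E_0)$, the series also converges for $E_0$. Carry out the construction above in $E_0$. It remains to remove the dependence on time.

Identify $\mathbb R^2$ with $\mathbb C$. Let $\chi$ be a compactly supported real Lipschitz function which equals one on $[0,e^{t_1/2}]$. Consider

$$dU=i\chi(|U|)U\,dW,\qquad dX=\sigma(\log^+|U|^2,X)\,dW,\qquad(U_0,X_0)=(1,0).$$

The coefficient is bounded and Lipschitz on $E$, and the first equation has a unique strong solution. By Itô's formula, $d|U|^2=\chi(|U|)^2|U|^2\,dt$. So $\log|U_t|^2$ equals $t$ up to time $t_1$ and is at least $t_1$ afterwards. The second equation is therefore (4.2). Propositions 4.6 and 4.5 show that (3) and (4) fail. □

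**5. Sharpness of the exponent $2/p$.** For smoother counterexamples we replace the subdivision of time by a subdivision of the plane, explored by a Brownian motion. All equations in this section have $H=\mathbb R^3$ and constant drift.

THEOREM 5.1. *Let $1\le p<2$ and $1<\alpha<2/p$.*

(1) *If $E$ contains the spaces $\ell^p_n$ uniformly, there is an equation (1.1) with $\sigma\in C_b^\alpha$ for which (3.1) fails for every $C$.*

(2) *Suppose also that $\alpha<\sqrt2$, and let $E$ be an infinite-dimensional $L^p$-space. Then there is an equation (1.1) with $\sigma\in C_b^\alpha$ which has no solution on any filtered probability space. There is another which has two strong solutions with different laws.*

A UMD space has nontrivial type, and its types and martingale types coincide [6]. If $p_E<2$, it contains the spaces $\ell^{p_E}_n$ uniformly, by the Maurey–Pisier theorem [13]. Theorems 3.2 and 5.1 therefore have the following consequence.

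COROLLARY 5.2. *Let $1<\alpha<2$, and consider the equations (1.1) with bounded Lipschitz drift and $\sigma\in C_b^\alpha$.*

(1) *In a UMD space, all these equations have unique regular solutions satisfying (3.1) if $\alpha>2/p_E$. This is false if $\alpha<2/p_E$.*

(2) *In an infinite-dimensional $L^p$-space with $\sqrt2\le p<2$, existence holds for all these equations if and only if $\alpha\ge2/p$. The same is true for uniqueness.*

REMARK 5.3. For $L^p$ with $p<\sqrt2$ and $\sqrt2\le\alpha<2/p$ we prove only the failure of (3.1). We do not know whether existence or uniqueness fails in this range.

Let $(B,W)$ be a Brownian motion in $\mathbb R^2\times\mathbb R$. Put $\lambda_k=e^{-k^2}$ and $\Gamma_k=\{z\in\mathbb Z^2:|z|\le2/\lambda_k\}$ for $k\ge1$. Fix smooth $[0,1]$-valued functions $\theta\ne0$, supported in $(\frac34,1)$, and $\psi\in C_c^\infty(\mathbb R^2)$, equal to one on the unit disc. Define

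$$\theta_k(t)=\theta(2^kt),\qquad\Psi_k(y)=\big(\psi(y/\lambda_k-z)\big)_{z\in\Gamma_k},\qquad N_k(t)=\int_0^t\theta_k(r)\Psi_k(B_r)\,dW_r,$$

and write $N_k=N_k(1)$. The supports of the translates of $\psi$ have bounded overlap. So the $j$th derivative of $\Psi_k:\mathbb R^2\to\ell^1(\Gamma_k)$ is $O(\lambda_k^{-j})$ for $j=0,1,2$.

LEMMA 5.4. *We have $\mathbb E\sup_t\|N_k(t)\|_{\ell^1}\lesssim\lambda_k^{-1}$. For $1\le s<2$ and $\varepsilon>0$, eventually $\|N_k\|_{\ell^s}\ge\lambda_k^{1-2/s+\varepsilon}$.*

PROOF. The first assertion follows from Doob's inequality in $\ell^2$ and $|\Gamma_k|\lesssim\lambda_k^{-2}$.

Given $B$, the vector $N_k$ is centered Gaussian. Let $w$ be the trace of its conditional covariance. Diagonalizing gives $\mathbb E(\exp(-u\|N_k\|_{\ell^2}^2)|B)\le(1+2uw)^{-1/2}$ for $u>0$. If $|B|\le1$ on $[0,2^{-k}]$, which holds eventually, then $w\gtrsim2^{-k}$. Taking $u=\lambda_k^{-2\varepsilon}$ and using the Borel–Cantelli lemma, we find that eventually $\|N_k\|_{\ell^2}\ge\lambda_k^\varepsilon$.

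On the other hand,

$$\mathbb E\|N_k\|_{\ell^4}^4=3\sum_z\mathbb E\Big(\int\theta_k(r)^2\psi(B_r/\lambda_k-z)^2\,dr\Big)^2\lesssim\int_0^1\!\!\int_0^1\mathbb P(|B_r-B_{r'}|\le C\lambda_k)\,dr\,dr'\lesssim k^2\lambda_k^2.$$

So eventually $\|N_k\|_{\ell^4}\le\lambda_k^{1/2-\varepsilon}$. Hölder's inequality gives $\|N_k\|_{\ell^s}\ge\|N_k\|_{\ell^2}^{4/s-1}\|N_k\|_{\ell^4}^{2-4/s}$. Since $\varepsilon$ was arbitrary, the lemma follows. □

PROOF OF THEOREM 5.1. In both parts, three coordinates of the state start at zero and have the differentials $dt$ and $dB$. The remaining coefficients may thus depend on $(t,B_t)$.

(1) Write $E=\mathbb R^3\oplus\mathbb R\oplus E_0$. As $E_0$ has finite codimension, there are embeddings $j_k:\ell^p(\Gamma_k)\to E_0$ with $\|v\|\le\|j_kv\|\lesssim\|v\|$. Fix $\beta\in(\alpha,2/p)$ and $\chi\in C_c^\infty(\frac12,2)$ with $\chi(1)=1$. For the last two components take

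$$du=0,\qquad dZ=\sum_k\lambda_k^\beta\,\chi(u/\lambda_k)\,\theta_k(t)\,j_k\Psi_k(B_t)\,dW.$$

The $k$th term has $C_b^\alpha$-norm $\lesssim\lambda_k^{\beta-\alpha}$, so the coefficient belongs to $C_b^\alpha$. Let $Z_0=0$. If $u=0$, then $Z=0$. If $u=\lambda_k$, only the $k$th term is active, and $Z_t=\lambda_k^\beta j_kN_k$ for $t\ge2^{-k}$. By Lemma 5.4, at no positive time is the solution Hölder continuous in the initial value with an exponent larger than $\beta+1-2/p$. This number is less than one, so (3.1) fails for small $t$.

(2) Every infinite-dimensional $L^p$-space contains a complemented copy of $\ell^p$. Composing the coefficients with a projection, we see that it suffices to treat a space isomorphic to $\ell^p$. By the assumptions we can choose $s$ and $\beta$ with

$$\max\{p,\alpha\}\le s<2/\alpha,\qquad\alpha<\beta<2/s.$$

*Step* 1. Let $E$ be the $\ell^p$-sum of $\mathbb R^3$ and the spaces $\mathbb R\oplus_p\ell^p(\mathbb N_0\times\Gamma_k)$, $k\ge1$, whose elements we denote by $(z_k,u_k)$. Consider the system

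$$dz_k=8^{-k}\theta(2^kt+\tfrac14)\,dW,\qquad du_k=\lambda_k^\beta\theta_k(t)\,A_k(u_{k+1}/\lambda_k,z_k)\otimes\Psi_k(B_t)\,dW,\tag{5.1}$$

with initial value zero. The maps $A_k:\ell^s(\mathbb N_0\times\Gamma_{k+1})\times\mathbb R\to\ell^1(\mathbb N_0)$ will be bounded by one and have $C_b^\alpha$-norm at most $C^k$. Since $\ell^1\subseteq\ell^p\subseteq\ell^s$ contractively, the coefficients of stage $k$ then have $C_b^\alpha$-norm $\lesssim2^{-k}+C^k\lambda_k^{\beta-\alpha}$ on $E$. This is summable, so $\sigma\in C_b^\alpha$.

For any solution, $u_{k+1}$ and $z_k$ have reached their final values before the support of $\theta_k$ begins. Writing $\bar z_k$ for the final value of $z_k$, we obtain

$$u_k(t)=\lambda_k^\beta\,\xi_k\otimes N_k(t),\qquad\xi_k=A_k\big(\lambda_{k+1}^\beta\lambda_k^{-1}\,\xi_{k+1}\otimes N_{k+1},\bar z_k\big).\tag{5.2}$$

As $\beta+1-2/s<1$, Lemma 5.4 shows that almost surely

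$$Q_k:=\lambda_{k+1}^\beta\lambda_k^{-1}\|N_{k+1}\|_{\ell^s}\to\infty.$$

For $u\in\ell^s(\mathbb N_0\times\Gamma_{k+1})$ with rows $u^i$ put

$$\pi_i(u)=\frac{\|u^i\|_{\ell^s}^s}{1+\|u\|_{\ell^s}^s}.$$

The map $u\mapsto(\|u^i\|_{\ell^s}^s)_i\in\ell^1$ has an $(s-1)$-Hölder derivative of norm $\lesssim\|u\|^{s-1}$. On the positive cone of $\ell^1$, the $j$th derivative of $w\mapsto w/(1+\sum_iw_i)$ is $\lesssim(1+\|w\|)^{-j}$ for $j=1,2$. By the chain rule, $\pi=(\pi_i)_i$ belongs to $C_b^s(\ell^s;\ell^1)$, uniformly in $k$. Let $(e_i)$ be the unit vector basis of $\ell^1(\mathbb N_0)$. Let $\chi:\mathbb R\to[0,1]$ be smooth, zero on $(-\infty,0]$ and one on $[1,\infty)$.

*Step* 2. To obtain nonexistence, let $F_k$ be the distribution function of the Gaussian variable $\bar z_k$, and put

$$A_k(u,z)=e_0+\sum_{i\ge0}\chi\Big(k^2\big(\pi_i(u)-\tfrac12-\tfrac14F_k(z)\big)\Big)(e_{i+1}-e_i+e_i-e_0).$$

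Thus the $i$th summand moves mass from $e_0$ to $e_{i+1}$. The sum is locally finite, and at most one $\pi_i(u)$ exceeds $\frac12$. The first two derivatives of $F_k$ grow at most exponentially in $k$. So $A_k$ has the required bounds.

Suppose that a solution exists. The variable $U_k=\frac12+\frac14F_k(\bar z_k)$ is uniform on $(\frac12,\frac34)$. It is independent of $\mathcal F_{2^{-k-1}}$, and hence of the final value of $u_{k+1}$. Therefore $\max_i\pi_i(u_{k+1}/\lambda_k)-U_k$ lies in $(0,k^{-2})$ with probability at most $4k^{-2}$. It follows that eventually $\xi_k=e_{i_k}$ for some $i_k\in\mathbb N_0$.

If $\xi_{k+1}=e_i$, then $\pi_i(u_{k+1}/\lambda_k)=Q_k^s/(1+Q_k^s)$, which tends to one. For large $k$ this gives $\xi_k=e_{i+1}$. Hence eventually $i_{k+1}=i_k-1$. This is impossible for a sequence of nonnegative integers.

*Step* 3. To obtain nonuniqueness, put $A_k(u,z)=\chi(2\pi_0(u))e_0$. One strong solution of (5.1) has $u_k=0$ for all $k$.

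For a second one, run the recursion in (5.2) downwards from $\xi_j=e_0$, and call the result $(\xi_k^j)_{k\le j}$. Whenever $Q_k\ge1$, the $k$th step maps $e_0$ to $e_0$. So, almost surely, for each $k$ the value $\xi^j_k$ is independent of $j$ for large $j$. The limits $\xi_k$ satisfy the recursion, are determined by the noise up to time $2^{-k-1}$, and eventually equal $e_0$. Since $\beta>1$, the first assertion of Lemma 5.4 shows that (5.2) defines a continuous $E$-valued process. It is a strong solution, and eventually $u_k\ne0$. The two solutions therefore have different laws. □
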